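\documentclass[10pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\bc}{bc}

\title[The basis problem for subspaces of $L_p$]{The finite-dimensional basis problem for subspaces of $L_p$, $1\le p<2$}
\author{Claude}
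\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $1\le p<2$. We prove that for every large $n$ the space $L_p$ has an $n$-dimensional subspace with basis constant at least
$$
n^{\frac1{2p}-\frac14}\exp\bigl(-C\sqrt{\log n\log\log n}\bigr).
$$
Thus the finite-dimensional basis problem has a negative answer inside $L_p$, and in particular for zonoids. We also obtain a subspace of $\ell_p$ with a finite-dimensional decomposition and no Schauder basis. Every operator on our finite-dimensional examples has almost all its eigenvalues close to one point, and for $p=1$ the exponent $1/4$ in this statement is optimal.

The norm is the sum of an $\ell_p$-norm and the Euclidean distance to a random subspace spanned by sparse vectors. The proof combines quotienting, Maurey sparsification and Euclidean thickening at each vertex of an expander graph.
\end{abstract}

\maketitle
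\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The basis constant measures how well a normed space can be equipped with an ordered system of coordinates. All spaces in this paper are real.

\begin{definition}[Basis constant]
For an $n$-dimensional normed space $X$, let $\bc(X)$ be the infimum, over all bases of $X$, of the largest norm of a partial sum projection. Put
$$
b_p(n):=\sup\{\bc(X): X\subset L_p,\ \dim X=n\}.
$$
\end{definition}

The finite-dimensional basis problem asks whether $\bc(X)$ is bounded independently of $X$. For subspaces of $L_p$, Lewis~\cite{Lewis} proved that
\begin{equation}\label{eq:lewis}
d_{\mathrm{BM}}(X,\ell_2^n)\le n^{|1/p-1/2|},
\end{equation}
and hence $b_p(n)\le n^{|1/p-1/2|}$. See \cite{JS} for a survey of these spaces.

Gluskin~\cite{Gluskin} and Szarek~\cite{Szarek83} solved the unrestricted problem in the negative, and Szarek obtained the optimal order $\sqrt n$. The method also works inside $L_q$ for $q>2$. Szarek~\cite{Szarek87} used such subspaces to build a space with a finite-dimensional decomposition and no basis. More generally, Mankiewicz and Tomczak-Jaegermann~\cite{MTJ} showed that a space whose subspaces have uniformly bounded basis constants must have weak cotype~$2$.

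These results leave open the case $1\le p<2$, where $L_p$ has cotype $2$. In that range Szankowski~\cite{Szankowski} found subspaces of $\ell_p$ without the approximation property, but this does not bound $b_p(n)$ from below. We know of no earlier proof in the literature that $b_p(n)$ is unbounded for any $p<2$.

For $1\le p<2$ write
$$
\beta=\beta(p):=\frac1{2p}-\frac14 .
$$
Given a subspace $F\subset\R^n$, let $X_p(F)$ be $\R^n$ with the norm
\begin{equation}\label{eq:norm}
\|x\|:=\bigl(n^{-\beta p}\|x\|_p^p+\dist(x,F)^p\bigr)^{1/p},
\end{equation}
where the distance is Euclidean. This space embeds isometrically in $\ell_p^n\oplus_p\ell_2^n$, and hence in $L_p$. For $p=1$ its dual ball is the zonoid $n^{-1/4}B_\infty^n+(B_2^n\cap F^\perp)$.

We show that, for a suitable $F$, every operator on $X_p(F)$ is almost scalar. Below, $\|T\|$ is the norm of $T$ on $X_p(F)$, and $\|\cdot\|_\op$ is the Euclidean operator norm.

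\begin{theorem}\label{thm:main}
There is a universal constant $C_0$ with the following property. Let $\omega(n):=\exp(C_0\sqrt{\log n\log\log n})$. For every sufficiently large $n$ there is a subspace $F\subset\R^n$ such that, for all $1\le p<2$, every operator $T$ on $X_p(F)$ can be written as
$$
T=\lambda\Id+R+E,\qquad \lambda\in\R,\quad \rank R\le \frac{35n}{\log^4 n},\quad \|E\|_\op\le \omega(n)n^{-\beta}\|T\|.
$$
\end{theorem}

\begin{corollary}\label{cor:bc}
For large $n$, every projection on this space with rank between $n/4$ and $3n/4$ has norm at least $n^\beta/(2\omega(n))$. In particular,
$$
b_p(n)\ge n^{\frac1{2p}-\frac14-o(1)}\qquad(1\le p<2).
$$
\end{corollary}

\begin{proof}
The kernel of $R$ meets both the kernel and the range of the projection nontrivially. Hence $|\lambda|\le\|E\|_\op$ and $|1-\lambda|\le\|E\|_\op$, so $\|E\|_\op\ge1/2$.
\end{proof}

\begin{corollary}
If the $n$-dimensional subspaces of a Banach space $Z$ have basis constants at most $n^{o(1)}$, then $Z$ has type $p$ for every $p<2$.
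\end{corollary}

\begin{proof}
Otherwise, by the Maurey--Pisier theorem~\cite{MP}, there is $r\in[1,2)$ such that $Z$ contains $2$-isomorphic copies of all $\ell_r^k$. Then $Z$ contains a $3$-isomorphic copy of each finite-dimensional subspace of $L_r$, contradicting Corollary~\ref{cor:bc}.
\end{proof}

The examples can be assembled into a single subspace of $\ell_p$.

\begin{theorem}\label{thm:infinite}
For every $1\le p<2$, the space $\ell_p$ has a closed subspace with an unconditional finite-dimensional decomposition and no Schauder basis.
\end{theorem}

Theorem~\ref{thm:main} also has a spectral form, which is sharp in $L_1$. Eigenvalues are complex and are counted with algebraic multiplicity.

\begin{proposition}\label{prop:sharp}
Let $n$ be large.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=2.6em]
\item If $T$ acts on the space of Theorem~\ref{thm:main}, then all but $Cn/\log^3n$ of its eigenvalues lie in one disc of radius $e\,\omega(n)n^{-\beta}\|T\|$.
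\item Every $n$-dimensional subspace of $L_1$ admits an operator of rank at most $n/2$ and norm at most $Cn^{1/4}\sqrt{\log n}$ that has at least $cn/\log n$ eigenvalues of modulus at least $1$.
\end{enumerate}
\end{proposition}

By (ii), no subspace of $L_1$ satisfies (i) with an exponent larger than $1/4$. We do not determine the exact growth of $b_p(n)$. Its exponent lies between $\beta$ and $2\beta$.

\subsection*{New ingredients}

Our starting point is Friedland's work~\cite{Friedland} on the Banach--Mazur distance to the cross-polytope, which builds on Tikhomirov's~\cite{Tikhomirov}. There, coefficients are split by size and the uncontrolled generators are removed by a quotient. Maurey's method~\cite{Pisier} then lowers the entropy, at the price of a Euclidean thickening. We use the same operations, but locally.

\subsubsection*{A sparse subspace in place of a quotient.}
The second term of \eqref{eq:norm} is a norm on $\R^n/F$. If $F$ is spanned by sparse vectors, these vectors are very short in $X_p(F)$, so every bounded operator almost preserves $F$. This lets us argue in the quotient, although $X_p(F)$ is a subspace of $L_p$. Sums of norms were used to constrain operators in \cite{Szankowski,KTJ}.

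\subsubsection*{Local entropy reduction.}
A sparse $F$ has too little randomness for a union bound over all operators. We take $F^\perp$ to be a real Tanner code~\cite{Tanner} with independent random constraints at the vertices. Maurey sparsification, in the entrywise form of \cite{AM}, then controls the interaction of any two vertices. The resulting estimate is a Euclidean analogue of the product expansion of random codes used in \cite{PK}. We iterate it along the graph, in the spirit of the spread boosting of Guruswami, Lee and Razborov~\cite{GLR}.

\subsection*{Outline of the proof}

Let $\|T\|=1$. The coordinates are the edges of a $D$-regular expander, where $D=n^{o(1)}$.

\subsubsection*{1) Coefficient splitting.}
Up to a Euclidean error $n^{-\beta+o(1)}$, the columns of $T$ have at most $n/D^2$ nonzero entries and $T$ preserves $F$.

\subsubsection*{2) One vertex.}
Suppose the columns have about $a$ entries, modulo $F$. After subtracting a scalar, the $D$ columns at a vertex then have a common support of size $a(\log n)^{C}$, again modulo $F$ and up to a thickening.

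\subsubsection*{3) Two endpoints.}
Each column belongs to two vertices. By expansion, their supports have a small intersection. This divides $a$ by $D^{1/4}$ and multiplies the thickening by a power of $\log n$.

\subsubsection*{4) Optimization.}
After about $\log n/\log D$ rounds only the scalars remain, and expansion forces them to agree. The choice of $D$ balances the initial loss against the accumulated thickening.

\subsection*{Parameter guide}
\begin{center}
\fbox{\begin{tabular}{ll}
$\ell=\log n$ & logarithmic scale\\
$D=\lceil\exp\sqrt{\ell\log\ell}\,\rceil$ & degree of the graph\\
$b=\lfloor n/D\rfloor$, $N=bD$ & number of vertices on each side, number of edges\\
$d=\lfloor D\ell^{-4}\rfloor$, $\delta=d/D$ & number and proportion of constraints at a vertex\\
$\sigma=D\ell^{-12}$ & sparsity allowed in the local estimates\\
$\eps=\ell^{-13}$, $\kappa=\eps D$ & threshold for closing a set of edges
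\end{tabular}}
\end{center}
Throughout, $n$ is large. Note that $D=n^{o(1)}$ and that $D$ exceeds every fixed power of $\ell$.

\subsection*{Organization of the paper}

Section~\ref{sec:prelim} defines $F$ and studies its coordinate quotients. The probabilistic estimates are proved in Section~\ref{sec:maurey}, and the two deterministic steps in Section~\ref{sec:support}. Section~\ref{sec:completion} proves Theorem~\ref{thm:main}. Theorem~\ref{thm:infinite} and Proposition~\ref{prop:sharp} are proved in Sections~\ref{sec:infinite} and~\ref{sec:sharp}. Appendix~\ref{app:standard} collects standard tools.

The letters $c,C$ stand for positive universal constants, not necessarily the same at each occurrence. We write $\R^I$ for the vectors supported on $I$, and $\|\cdot\|_\HS$, $\|\cdot\|_{S_1}$ for the Hilbert--Schmidt and trace norms.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}

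\subsection{The graph and its closed sets}

By \cite{MSS} there is a $D$-regular bipartite multigraph, with sides $V_1,V_2$ of size $b$, whose nontrivial eigenvalues have modulus at most $2\sqrt D$. The expander mixing lemma gives
\begin{equation}\label{eq:mixing}
\Bigl|e(U_1,U_2)-\frac{D|U_1||U_2|}{b}\Bigr|\le2\sqrt{D|U_1||U_2|}\qquad(U_j\subset V_j),
\end{equation}
where $e(U_1,U_2)$ counts the edges between $U_1$ and $U_2$. Label the edges by $[N]$. For a vertex $v$, we also write $v$ for the set of its $D$ edges.

\begin{definition}[Closed sets]
A set $I\subset[N]$ is \emph{$k$-closed} if every vertex $v$ satisfies $v\subset I$ or $|v\cap I|\le k$.
\end{definition}

The union of a $k$-closed set and a $k'$-closed set is $(k+k')$-closed.

\begin{lemma}[Closure]\label{lem:closure}
Every $A\subset[N]$ lies in a $\kappa$-closed set $\overline A$ with $|\overline A|\le10\eps^{-2}|A|$.
\end{lemma}

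\begin{proof}
If $|A|>\eps^2N/10$, take $\overline A=[N]$. Otherwise start from $A$. As long as some vertex has more than $\kappa$, but not all, of its edges in the current set, add all its edges.

Let $W$ be the set of the first $t$ vertices used, where $t\le\eps b$. Each of them had more than $\kappa$ edges that lie in $A$ or lead to an earlier vertex of $W$. By \eqref{eq:mixing},
$$
\kappa t\le2|A|+e(W\cap V_1,W\cap V_2)\le 2|A|+\frac{Dt^2}{4b}+\sqrt D\,t\le2|A|+\frac{\kappa t}2 .
$$
Thus $t\le4|A|/\kappa\le0.4\,\eps b$. So the process stops before $t$ reaches $\lfloor\eps b\rfloor$, and the final set has at most $|A|+4D|A|/\kappa\le5|A|/\eps$ elements.
\end{proof}

\subsection{The random subspace}

For each vertex $v$ let $G_v$ be a $d\times D$ matrix whose columns are indexed by the edges of $v$. All entries of all these matrices are independent and uniform on $\{\pm d^{-1/2}\}$. Let $F_v\subset\R^v$ be the row space of $G_v$, and let $P_v$ be the orthogonal projection onto $F_v$. Define
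$$
F:=\sum_vF_v\subset\R^N\subset\R^n,\qquad P^{(j)}:=\sum_{v\in V_j}P_v\quad(j=1,2).
$$
Each $P^{(j)}$ is an orthogonal projection, and $\dim F\le2\delta N$.

Call a vector \emph{sparse} if it has at most $\sigma$ nonzero entries. Call a matrix \emph{doubly sparse} if all its rows and columns are sparse.

\begin{proposition}[Good realizations]\label{prop:good}
With probability tending to $1$, the following hold for all vertices $v,w$.
\begin{enumerate}[label=\textnormal{(G\arabic*)},leftmargin=3em]
\item The eigenvalues of $G_vG_v^\top$ lie in $[1/(2\delta),2/\delta]$.
\item $\frac12\|x\|_2^2\le\|G_vx\|_2^2\le2\|x\|_2^2$ for every sparse $x\in\R^v$.
\item For every doubly sparse $M\in\R^{w\times v}$,
$$
\|G_wMG_v^\top\|_\HS\le C\ell\|M\|_\HS+\mathbf 1_{\{v=w\}}\,d^{-1/2}|\tr M| .
$$
\item $\|P^{(1)}P^{(2)}\|_\op\le1/4$.
\end{enumerate}
\end{proposition}

This is proved in Section~\ref{sec:maurey}. Outside that section we fix such a realization. Since $P_v=G_v^\top(G_vG_v^\top)^{-1}G_v$ on $\R^v$, properties (G1) and (G2) give
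\begin{gather}
\tfrac\delta4\|x\|_2^2\le\|P_vx\|_2^2\le4\delta\|x\|_2^2\qquad(x\in\R^v\text{ sparse}),\label{eq:rip}\\
\|P_wMP_v\|_\HS\le2\delta\|G_wMG_v^\top\|_\HS\qquad(M\in\R^{w\times v}).\label{eq:PG}
\end{gather}

\subsection{Coordinate quotients}

For $I\subset[N]$ let $Q_I$ be the orthogonal projection of $\R^N$ onto $(F+\R^I)^\perp$, and put $Q:=Q_\emptyset$. Thus $\|Q_Iy\|_2=\dist(y,F+\R^I)$, which decreases as $I$ grows.

\begin{lemma}[Quotient estimate]\label{lem:quotient}
If $I$ is $\sigma$-closed and $x\in\R^N$ vanishes on $I$, then
$$
\|(\Id-Q_I)x\|_2^2\le2\sum_w\|P_wx\|_2^2 .
$$
\end{lemma}

\begin{proof}
For $j=1,2$ let $U_j$ be the sum of the $F_w$ with $w\in V_j$ and $w\not\subset I$. Let $U_3:=\R^I$. Then $F+\R^I=U_1+U_2+U_3$.

By (G4), $\|P_{U_1}P_{U_2}\|_\op\le1/4$. By \eqref{eq:rip}, $\|P_{U_j}P_{U_3}\|_\op\le2\sqrt\delta\le1/4$ for $j=1,2$. Hence $\|u_1+u_2+u_3\|_2^2\ge\frac12\sum_j\|u_j\|_2^2$ whenever $u_j\in U_j$. For a unit vector $u=u_1+u_2+u_3$ it follows that
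$$
\langle x,u\rangle^2\le\Bigl(\sum_j\|P_{U_j}x\|_2\|u_j\|_2\Bigr)^2\le2\sum_j\|P_{U_j}x\|_2^2 .
$$
Since $P_{U_3}x=0$, this proves the lemma.
\end{proof}

\begin{lemma}[Intersections are stable under thickening]\label{lem:intersection}
If $A,B$ are $(\sigma/2)$-closed, then for all $y\in\R^N$,
$$
\|Q_{A\cap B}\,y\|_2\le3\bigl(\|Q_Ay\|_2+\|Q_By\|_2\bigr).
$$
\end{lemma}

\begin{proof}
Choose $y_A\in\R^A$ with $\|Q(y-y_A)\|_2=\|Q_Ay\|_2$, and choose $y_B\in\R^B$ likewise. Let $F_0$ be the sum of the $F_w$ with $w\subset A$ or $w\subset B$. Put $z:=(\Id-P_{F_0})(y_A-y_B)$, which is supported on $A\cup B$.

At each vertex $w$, either $P_wz=0$ or the restriction $z|_w$ is sparse. Lemma~\ref{lem:quotient} with $I=\emptyset$ and \eqref{eq:rip} give $\|(\Id-Q)z\|_2^2\le16\delta\|z\|_2^2$. Therefore
$$
\|z\|_2\le2\|Qz\|_2=2\|Q(y_A-y_B)\|_2\le2\bigl(\|Q_Ay\|_2+\|Q_By\|_2\bigr).
$$
By the definition of $F_0$, we can write $z=(y_A-f_A)-(y_B-f_B)$ with $f_A\in F\cap\R^A$ and $f_B\in F\cap\R^B$. The vector $y_A-f_A$ is supported on $A$ and agrees with $z$ on $A\setminus B$. So $\|Q_{A\cap B}\,y_A\|_2\le\|z\|_2$. Finally, $\|Q_{A\cap B}(y-y_A)\|_2\le\|Q_Ay\|_2$.
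\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Maurey sparsification and the two-sided estimate}\label{sec:maurey}

Let $\mathcal M$ be the set of doubly sparse $D\times D$ matrices with $\|M\|_\HS\le1$. Let $\mathcal N(u)$ be the least number of $\|\cdot\|_\op$-balls of radius $u$ needed to cover $\mathcal M$.

\subsection{Entropy reduction}

\begin{lemma}[Maurey sparsification]\label{lem:maurey}
For $0<u\le1$,
$$
\log\mathcal N(u)\le C\sigma u^{-2}\log D\,\log(D/u).
$$
Consequently, Talagrand's functional satisfies $\gamma_2(\mathcal M,\|\cdot\|_\op)\le C\sqrt\sigma\log^2D$.
\end{lemma}

\begin{proof}
Let $M\in\mathcal M$. Delete the entries of modulus at most $u/(4\sigma)$. By the Schur test, this changes $M$ by at most $u/4$ in operator norm.

Put $t:=C\sigma u^{-2}\log D$. Keep each remaining entry independently with probability $p_{ij}:=\min(1,tM_{ij}^2)$, and divide it by $p_{ij}$ if it is kept. The centered entries are bounded by $4\sigma/(tu)$ and have variance at most $1/t$. There are at most $\sigma$ of them in each row and column. By Lemma~\ref{lem:bernstein}, the sampling error is at most $u/4$ in operator norm with probability at least $3/4$. By Markov's inequality, at most $2t$ entries are kept with probability at least $1/2$.

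Hence $M$ is within $u/2$ of a matrix with at most $2t$ nonzero entries, each of modulus at most $2$. Rounding these entries to multiples of $u/(2D)$ costs at most another $u/2$. There are at most $(CD^3/u)^{2t}$ possible outcomes, which proves the first claim.

For the second claim use Dudley's bound $\gamma_2\le C\int_0^1\sqrt{\log\mathcal N(u)}\,du$. Apply the first claim for $u\ge1/D$, and the volume bound $\mathcal N(u)\le(3/u)^{D^2}$ for $u<1/D$.
\end{proof}

\begin{lemma}[Decoupled estimate]\label{lem:decoupled}
Let $G$ be distributed as $G_v$. Let $G'$ be a fixed $d\times D$ matrix such that $\|G'\|_\op^2\le2/\delta$ and $\|G'x\|_2^2\le2\|x\|_2^2$ for all sparse $x$. Then, for $q:=10\ell$,
$$
\Bigl\|\sup_{M\in\mathcal M}\|GMG'^\top\|_\HS\Bigr\|_{L_q}\le C .
$$
\end{lemma}

\begin{proof}
Write $GMG'^\top=A_M\xi$, where $\xi=\sqrt d\,G$ is viewed as a vector of independent signs. Since the rows of $M$ are sparse, $\|A_M\|_\HS=\|MG'^\top\|_\HS\le\sqrt2$. The map $M\mapsto A_M$ is linear, and $\|A_M\|_\op\le\sqrt{2/(\delta d)}\,\|M\|_\op$ for every matrix $M$. By Lemmas~\ref{lem:KMR} and~\ref{lem:maurey}, the left-hand side is at most
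$$
C\Bigl(1+\frac{\sqrt\sigma\log^2D+\sqrt q}{\sqrt{\delta d}}\Bigr).
$$
This is bounded, because $\delta d\ge D\ell^{-8}/2$, $\sigma=D\ell^{-12}$ and $\log D\le\ell$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:good}}

Let $\mathcal G_v$ be the event that (G1) and (G2) hold at $v$. By Lemma~\ref{lem:signs}, $\PP(\mathcal G_v^c)\le4e^{-cd}\le n^{-10}$.

\subsubsection*{Step 1: (G3) for $v\ne w$.}
Condition on $G_v$ and apply Lemma~\ref{lem:decoupled} and Markov's inequality. The probability that $\mathcal G_v$ holds and (G3) fails is at most $e^{-q}=n^{-10}$.

\subsubsection*{Step 2: (G3) for $v=w$, off the diagonal.}
Let $J$ be a uniformly random subset of $v$, and let $\Pi_J$ be the coordinate projection onto $\R^J$. If $M$ has zero diagonal, then $M=4\EE_J\,\Pi_JM\Pi_{J^c}$. For fixed $J$ the matrices $G_v\Pi_J$ and $G':=G_v\Pi_{J^c}$ are independent. On $\mathcal G_v$, the matrix $G'$ satisfies the hypotheses of Lemma~\ref{lem:decoupled}. Condition on $G'$, apply that lemma, and use Minkowski's inequality in $J$. This gives
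$$
\Bigl\|\mathbf 1_{\mathcal G_v}\sup\bigl\{\|G_vMG_v^\top\|_\HS:\ M\in\mathcal M\text{ has zero diagonal}\bigr\}\Bigr\|_{L_q}\le C .
$$
Now use Markov's inequality as in Step 1.

\subsubsection*{Step 3: (G3) for $v=w$, on the diagonal.}
Let $g_i$ be the columns of $G_v$ and put $Y_i:=g_ig_i^\top-\Id/d$. For $M=\mathrm{diag}(t_i)$,
$$
G_vMG_v^\top=\frac{\tr M}{d}\Id+\sum_it_iY_i .
$$
The first term has Hilbert--Schmidt norm $d^{-1/2}|\tr M|$. The $Y_i$ are independent and centered. They satisfy $\|Y_i\|_\HS\le1$ and $\EE\langle Y_i,Z\rangle^2\le2d^{-2}\|Z\|_\HS^2$ for every $Z$. Also $2D/d^2\le1$. Apply Lemma~\ref{lem:bernstein}, with $L=\nu=1$, to the $d^2\times D$ matrix with columns $Y_i$. Its norm is at most $C\ell$ with probability at least $1-n^{-10}$.

\subsubsection*{Step 4: (G4).}
Let $W_j$ be the $bd\times N$ matrix obtained by stacking the matrices $\sqrt\delta\,G_v$, $v\in V_j$, each acting on its own coordinates. Under (G1) we have $W_jW_j^\top\succeq\Id/2$, so $\|P^{(1)}P^{(2)}\|_\op\le2\|W_1W_2^\top\|_\op$.

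The columns $W_je_i$ are independent and centered, have norm $\sqrt\delta$, and satisfy $\EE W_jW_j^\top=\Id$. So Lemma~\ref{lem:bernstein} applies to $W_1W_2^\top=\sum_i(W_1e_i)(W_2e_i)^\top$ with $L=\nu=\delta$. With probability at least $1-n^{-10}$ it gives $\|W_1W_2^\top\|_\op\le C\sqrt{\delta\ell}\le1/8$.

A union bound over the pairs of vertices completes the proof.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Shrinking the supports of the columns}\label{sec:support}

In this section $T$ is an arbitrary $N\times N$ matrix. We measure its failure to preserve $F$ by
$$
\zeta_v:=\|QTP_v\|_\HS,\qquad \zeta^2:=\frac1N\sum_v\zeta_v^2 .
$$

\begin{definition}[Support systems]
A \emph{support system} consists of a set $I\subset[N]$ and sets $A_i\subset[N]$ with $i\in A_i$, for $i\in[N]$. Its \emph{size} $a$ and its \emph{error} $\rho$ are given by
$$
a:=\frac1N\sum_i|A_i|,\qquad \rho^2:=\frac1N\sum_i\|Q_{I\cup A_i}Te_i\|_2^2 .
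$$
For a vertex $v$ we also put $\rho_v^2:=\sum_{i\in v}\|Q_{I\cup A_i}Te_i\|_2^2$.
\end{definition}

\subsection{One vertex}

\begin{lemma}[Common support at a vertex]\label{lem:local}
Consider a support system in which $I$ is $(\sigma-\kappa)$-closed. For every vertex $v$ there are $\lambda_v\in\R$ and a $\kappa$-closed set $I_v$ such that
$$
|I_v|\le\frac{100}{\eps^5D}\sum_{i\in v}|A_i|
\qquad\text{and}\qquad
\sum_{i\in v}\|Q_{I\cup I_v}(T-\lambda_v\Id)e_i\|_2^2\le\frac{16}\delta(\rho_v+\zeta_v)^2 .
$$
\end{lemma}

\begin{proof}
\emph{Step 1: the quotient.}
Put $\Omega_i:=\overline{A_i}$ for $i\in v$. Let $H$ be the set of coordinates that lie in more than $\kappa$ of the $\Omega_i$, and put $I_v:=\overline H$. Since $|H|\le\kappa^{-1}\sum_{i\in v}|\Omega_i|$, the bound on $|I_v|$ follows from Lemma~\ref{lem:closure}. The set $K:=I\cup I_v$ is $\sigma$-closed.

\smallskip\emph{Step 2: a minimal representative.}
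Let $\iota:\R^v\to\R^N$ be the inclusion. Choose $S:\R^v\to\R^N$ with $Se_i\in\R^{A_i}$ and $\|Q_I(Te_i-Se_i)\|_2=\|Q_{I\cup A_i}Te_i\|_2$ for all $i\in v$. Then
\begin{equation}\label{eq:TS}
\|Q_K(T\iota-S)\|_\HS\le\rho_v .
\end{equation}
Let $\mathcal L\subset\R^{N\times v}$ be the span of the following matrices: $\iota$; all $xe_i^\top$ with $x\in\R^K$; and all $fe_i^\top$ with $f\in F_w$ and $w\subset\Omega_i$. Let $M$ be the component of $S$ that is Hilbert--Schmidt orthogonal to $\mathcal L$. Then:
\begin{enumerate}[label=(\alph*),leftmargin=2.6em]
\item $Q_KM=Q_K(S-\lambda_v\iota)$ for some $\lambda_v\in\R$;
\item $Me_i$ is supported on $\Omega_i\setminus K$, so each row of $M$ has at most $\kappa$ nonzero entries;
\item $P_wMe_i=0$ whenever $w\subset\Omega_i$;
\item $\sum_{i\in v}M_{ii}=0$.
\end{enumerate}
The range of $\iota P_v$ lies in $F$. Hence (a) and \eqref{eq:TS} give
\begin{equation}\label{eq:upper}
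\|Q_KMP_v\|_\HS=\|Q_KSP_v\|_\HS\le\rho_v+\zeta_v .
\end{equation}

\emph{Step 3: a lower bound in the quotient.}
By (b) and \eqref{eq:rip}, applied to each row,
\begin{equation}\label{eq:rows}
\|MP_v\|_\HS^2\ge\tfrac\delta4\|M\|_\HS^2 .
\end{equation}
For each vertex $w$, form $M_w\in\R^{w\times v}$ by taking the rows of $M$ in $w$ and replacing column $i$ by zero whenever $w\subset\Omega_i$. By (c), $P_wM=P_wM_w$. By (b), and since each $\Omega_i$ is $\kappa$-closed, $M_w$ is doubly sparse. Each edge has two endpoints, so $\sum_w\|M_w\|_\HS^2\le2\|M\|_\HS^2$.

We next bound $\tr M_v$. If more than $\kappa$ indices $i$ satisfy $v\subset\Omega_i$, then $v\subset H\subset K$ and $M_v=0$. Otherwise (d) expresses $-\tr M_v$ as a sum of at most $\kappa$ entries of $M$. In both cases $|\tr M_v|\le\sqrt\kappa\,\|M\|_\HS\le\sqrt d\,\|M\|_\HS$.

The columns of $MP_v$ vanish on $K$. By Lemma~\ref{lem:quotient}, \eqref{eq:PG} and (G3),
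$$
\|(\Id-Q_K)MP_v\|_\HS^2\le2\sum_w\|P_wM_wP_v\|_\HS^2\le C\delta^2\ell^2\|M\|_\HS^2\le\tfrac\delta8\|M\|_\HS^2 .
$$
Together with \eqref{eq:rows}, this gives $\|Q_KMP_v\|_\HS^2\ge\frac\delta8\|M\|_\HS^2$. So \eqref{eq:upper} yields $\|M\|_\HS\le\sqrt{8/\delta}\,(\rho_v+\zeta_v)$. By (a) and \eqref{eq:TS},
\[
\|Q_K(T-\lambda_v\Id)\iota\|_\HS\le\rho_v+\|M\|_\HS\le4\delta^{-1/2}(\rho_v+\zeta_v).\qedhere
\]
\end{proof}

Put $\eta_{v,i}:=\|Q_{I\cup I_v}(T-\lambda_v\Id)e_i\|_2$ for $i\in v$. Since $\sum_v\rho_v^2=2N\rho^2$, summing the lemma over all vertices gives
\begin{equation}\label{eq:summed}
\sum_v|I_v|\le200\eps^{-5}ba,\qquad \frac1N\sum_v\sum_{i\in v}\eta_{v,i}^2\le\frac{64}\delta(\rho+\zeta)^2 .
\end{equation}

\subsection{Two endpoints}

\begin{lemma}[One round]\label{lem:round}
Let $(I,(A_i))$ be a support system of size $a$ and error $\rho$, where $I$ is $(\sigma/2-2\kappa)$-closed. Then there are a $\kappa$-closed set $J$ and a support system $(I\cup J,(A_i'))$, of size $a'$ and error $\rho'$, such that
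$$
|J|\le2000\eps^{-7}\sqrt D\,a,\qquad a'\le1+D^{-1/4}a,\qquad \rho'+\zeta\le\delta^{-1}(\rho+\zeta).
$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:local} at every vertex. For $k\in[N]$ let $U_k$ be the set of vertices $v$ with $k\in I_v$. Put
$$
H:=\{k:|U_k|>b/\sqrt D\},\qquad J:=\overline H .
$$
Since $\sum_k|U_k|=\sum_v|I_v|$, the bound on $|J|$ follows from \eqref{eq:summed} and Lemma~\ref{lem:closure}. For an edge $i$ with endpoints $v,w$, define
$$
A_i':=\{i\}\cup\bigl((I_v\cap I_w)\setminus H\bigr).
$$
If $k\notin H$, then by \eqref{eq:mixing} the set $U_k$ spans at most $D|U_k|^2/(4b)+\sqrt D|U_k|\le2\sqrt D|U_k|$ edges. Therefore
$$
a'\le1+\frac{2\sqrt D}N\sum_k|U_k|\le1+400\eps^{-5}D^{-1/2}a\le1+D^{-1/4}a .
$$

The sets $I\cup I_v\cup\{i\}$ and $I\cup I_w\cup\{i\}$ are $(\sigma/2)$-closed, and their intersection lies in $I\cup J\cup A_i'$. The distances from $Te_i$ to the corresponding subspaces are at most $\eta_{v,i}$ and $\eta_{w,i}$. Lemma~\ref{lem:intersection} gives
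$$
\|Q_{I\cup J\cup A_i'}Te_i\|_2\le3(\eta_{v,i}+\eta_{w,i}).
$$
By \eqref{eq:summed}, $\rho'\le34\delta^{-1/2}(\rho+\zeta)$. The last claim follows because $\delta$ is small.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Completion of the proof}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\|T\|=1$. The coordinate projection onto $\R^N$ is a contraction of $X_p(F)$, because $F\subset\R^N$. Compressing $T$ to $\R^N$ changes it by an operator of rank at most $2D$. We first treat this compression, and still denote it by $T$. Recall that $1/p-1/2=2\beta\le1/2$.

\subsubsection*{Step 1: the initial support system.}
If $f\in F_v$, then $f$ has at most $D$ nonzero entries, so
$$
\|QTf\|_2\le\|f\|=n^{-\beta}\|f\|_p\le\sqrt D\,n^{-\beta}\|f\|_2 .
$$
Summing over orthonormal bases of the $F_v$ gives $\zeta^2\le2d\,n^{-2\beta}$. In particular, $\zeta\le Dn^{-\beta}$.

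Next, $\|e_i\|\le2$, so $\|Te_i\|_p\le2n^\beta$. Put $s:=\lfloor N/D^2\rfloor\ge n/(4D^2)$. Let $A_i$ consist of $i$ and the positions of the $s$ largest entries of $Te_i$ in modulus. The remaining entries have Euclidean norm at most $s^{-2\beta}\|Te_i\|_p\le4Dn^{-\beta}$. With $I=\emptyset$ we obtain a support system such that
$$
a_0\le N/D^2+1,\qquad \rho_0+\zeta\le5Dn^{-\beta}.
$$

\subsubsection*{Step 2: iteration.}
Apply Lemma~\ref{lem:round} $t_0:=\lceil4\ell/\log D\rceil$ times. Note that $t_0\le5\sqrt{\ell/\log\ell}$. After $t\le t_0$ rounds the set $I$ is $t\kappa$-closed. Since $\sigma=\ell\kappa$, the hypothesis of the lemma holds throughout.

After $t$ rounds the size is at most $2+D^{-t/4}a_0$. The final system therefore satisfies
$$
a\le3,\qquad |I|\le2000\,t_0\,\eps^{-7}\sqrt D\,(a_0+2)\le N/D,\qquad \rho+\zeta\le5D\delta^{-t_0}n^{-\beta}.
$$
Apply Lemma~\ref{lem:local} to this system at every vertex. Put
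$$
\Pi:=Q_{I\cup\bigcup_vI_v},\qquad \eta:=8\delta^{-1}(\rho+\zeta).
$$
By \eqref{eq:summed}, the set $I\cup\bigcup_vI_v$ has at most $(1+600\eps^{-5})N/D\le\delta N$ elements. Hence
\begin{equation}\label{eq:final}
\rank(\Id-\Pi)\le3\delta N,\qquad \sum_v\sum_{i\in v}\|\Pi(T-\lambda_v\Id)e_i\|_2^2\le\delta N\eta^2 .
\end{equation}
The choice of $D$ gives $4\eta\le\omega(n)n^{-\beta}$ when $C_0$ is large enough.

\subsubsection*{Step 3: the scalars agree.}
By the first bound in \eqref{eq:final}, $\|\Pi e_i\|_2^2\ge1/2$ for all but $6\delta N$ edges $i$. By the second, for all but $\delta N$ edges $i$ we have $\|\Pi(T-\lambda_v\Id)e_i\|_2\le\eta$ at both endpoints $v$. So the endpoints $v,w$ of all but $7\delta N$ edges satisfy $|\lambda_v-\lambda_w|\le3\eta$.

Let $\lambda$ be a median of $(\lambda_w)_{w\in V_2}$. Put
$$
U_1:=\{v\in V_1:\lambda_v>\lambda+3\eta\},\qquad U_2:=\{w\in V_2:\lambda_w\le\lambda\}.
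$$
Every edge between these sets is exceptional, and $|U_2|\ge b/2$. By \eqref{eq:mixing},
$$
7\delta N\ge e(U_1,U_2)\ge D|U_1|/2-2N/\sqrt D ,
$$
so $D|U_1|\le15\delta N$. The same bound holds for the vertices of $V_1$ with $\lambda_v<\lambda-3\eta$.

\subsubsection*{Step 4: the decomposition.}
Let $\Lambda$ be the diagonal matrix with $\Lambda e_i=\lambda_ve_i$ for $i\in v\in V_1$. Then
$$
T-\lambda\Id=(\Id-\Pi)(T-\Lambda)+\Pi(T-\Lambda)+(\Lambda-\lambda\Id).
$$
The first term has rank at most $3\delta N$. By \eqref{eq:final}, the second has at most $\delta N$ singular values larger than $\eta$. By Step~3, the third has at most $30\delta N$ singular values larger than $3\eta$. Thus $T-\lambda\Id=R+E$ with $\rank R\le34\delta N$ and $\|E\|_\op\le4\eta$.

Returning to $\R^n$ adds at most $2D$ to the rank, and $34\delta N+2D\le35n/\ell^4$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
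\section{A subspace of $\ell_p$ without a basis}\label{sec:infinite}

As in \cite{Szarek87}, we sum examples whose exponents tend to $2$. The sum must now be taken in the sense of $\ell_p$, so we have to control factorizations through $\ell_p$-sums of Hilbert spaces.

\begin{lemma}[Factorization estimate]\label{lem:factor}
Let $1\le p<r<2$, and assume that $\beta:=\beta(r)\le\beta(p)/2$. Let $X=X_r(F)$ for any $F\subset\R^n$, and let $Y=(\bigoplus_mH_m)_p$ with Hilbert spaces $H_m$. Then for all $B:X\to Y$ and $A:Y\to X$,
$$
\|AB\|_{S_1}\le Cn^{1-\beta}\|A\|\|B\| .
$$
\end{lemma}

\begin{proof}
Assume $\|A\|=\|B\|=1$, and let $A_m,B_m$ be the components of $A,B$. Let $\xi\in\R^n$ have entries $\xi_j=\chi_j\epsilon_j$. Here all variables are independent, the $\epsilon_j$ are random signs, and the $\chi_j$ are Bernoulli variables of mean $\theta:=n^{-1/2}$. From \eqref{eq:norm} we get $\EE\|\xi\|^r\le2n^{r/4}$. Put
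$$
\mu_m^p:=\EE\Bigl(\sum_j\chi_j\|B_me_j\|^2\Bigr)^{p/2}.
$$
By the Kahane--Khintchine inequality, $\sum_m\mu_m^p\le C\,\EE\|B\xi\|^p\le Cn^{p/4}$.

Apply Lemma~\ref{lem:split} to the column norms of each $B_m$. This splits the columns into two groups, giving $B_m=B_m'+B_m''$ with
$$
\sum_j\|B_m'e_j\|^p\le C\sqrt n\,\mu_m^p,\qquad \|B_m''\|_\HS\le Cn^{1/4}\mu_m .
$$

For the first part, H\"older's inequality gives
$$
\sum_j\|B'e_j\|_Y\le n^{1-1/p}\bigl(Cn^{1/2+p/4}\bigr)^{1/p}\le Cn^{1-\beta(p)}.
$$
Since $\|x\|_2\le n^\beta\|x\|$ on $X$, we obtain $\|AB'\|_{S_1}\le\sum_j\|AB'e_j\|_2\le Cn^{1+\beta-\beta(p)}\le Cn^{1-\beta}$.

For the second part, let $p'\in(2,\infty]$ be the exponent conjugate to $p$. Every sign vector $\epsilon$ has norm at most $n^\beta n^{1-1/r}=n^{1/2-\beta}$ in $X^*$. Since $\|A_m\|_\HS^2=\EE\|A_m^*\epsilon\|^2$, Jensen's inequality gives
$$
\bigl\|(\|A_m\|_\HS)_m\bigr\|_{p'}\le\max_\epsilon\|A^*\epsilon\|_{Y^*}\le n^{1/2-\beta}.
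$$
Also $\|(\|B_m''\|_\HS)_m\|_p\le C\sqrt n$. Hence $\|AB''\|_{S_1}\le\sum_m\|A_m\|_\HS\|B_m''\|_\HS\le Cn^{1-\beta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Let $n_0:=4$. Given $n_{k-1}$, choose $r_k\in(p,2)$ so that $\beta_k:=\beta(r_k)$ satisfies $\beta_k\le\beta(p)/2$ and $n_{k-1}^{2\beta_k}\le2$. Then choose $n_k>n_{k-1}$ so large that Theorem~\ref{thm:main} applies with $\rank R\le n_k/10$, and
\begin{equation}\label{eq:growth}
\sqrt{n_{k-1}}\;\omega(n_k)\,n_k^{-\beta_k}\le1/k .
\end{equation}
Let $X_k$ be the $n_k$-dimensional space of Theorem~\ref{thm:main} with exponent $r_k$, and put $Z:=(\bigoplus_kX_k)_p$. The space $L_{r_k}$ embeds isometrically in $L_p$, so each $X_k$ is $2$-isomorphic to a subspace of some $\ell_p^{M}$. Hence $Z$ embeds isomorphically in $\ell_p$. The $X_k$ form an unconditional decomposition of $Z$.

Suppose that $Z$ has a basis whose partial sum projections $S_0=0,S_1,S_2,\dots$ have norm at most $K$. Fix a large $k$ and write $n=n_k$. Let $\pi$ be the natural projection onto $X_k$, and put $T_j:=\pi S_j|_{X_k}$. By Theorem~\ref{thm:main} and \eqref{eq:growth},
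$$
T_j=\lambda_j\Id+R_j+E_j,\qquad \rank R_j\le n/10,\qquad \|E_j\|_\op\le\eta:=K/k .
$$

We use the following fact repeatedly: if $\mu\Id-E$ is singular, then $|\mu|\le\|E\|_\op$. Since $T_0=0$, it gives $|\lambda_0|\le\eta$. Since $\rank(T_{j+1}-T_j)\le1$, it gives $|\lambda_{j+1}-\lambda_j|\le2\eta$. Since $T_j\to\Id$, it gives $|\lambda_j-1|\le2\eta$ for large $j$. So we can fix $j$ with $|\lambda_j-1/2|\le\eta$.

Now $T_j-T_j^2=\pi S_j(\Id-\pi)S_j|_{X_k}$. This operator factors through $(\bigoplus_{m\ne k}Y_m)_p$, where $Y_m\subset X_m$ is the $m$th coordinate projection of $S_jX_k$. By \eqref{eq:lewis}, $Y_m$ is $2$-Euclidean for $m>k$ and $\sqrt{n_{k-1}}$-Euclidean for $m<k$. Lemma~\ref{lem:factor} and \eqref{eq:growth} give $\|T_j-T_j^2\|_{S_1}\le CK^2n/k$. Hence $T_j-T_j^2$ is within $CK^2/k$, in $\|\cdot\|_\op$, of an operator of rank at most $n/10$.

On the other hand, up to an operator of rank at most $n/5$,
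$$
T_j-T_j^2=(\lambda_j-\lambda_j^2)\Id+(1-2\lambda_j)E_j-E_j^2 .
$$
Therefore $1/4-\eta^2\le\lambda_j-\lambda_j^2\le3\eta^2+CK^2/k$. This is false for large $k$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Optimality of the spectral estimate}\label{sec:sharp}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
(i) Let $\|T\|=1$ and $\eta:=\omega(n)n^{-\beta}$. We may assume $\eta<1$, since all eigenvalues lie in the unit disc. From $n^{-\beta}\|x\|_2\le\|x\|\le2n^\beta\|x\|_2$ we get $\|T\|_\op\le2\sqrt n$. Thus, in the notation of Theorem~\ref{thm:main}, $|\lambda|\le2\sqrt n+1$ and $\|T-\lambda\Id\|_\op\le5\sqrt n$.

At most $r:=\rank R$ singular values of $T-\lambda\Id$ exceed $\eta$. Suppose that $k>r$ of its eigenvalues have modulus larger than $e\eta$. Weyl's inequality gives $(e\eta)^k\le(5\sqrt n)^r\eta^{k-r}$. Since $\eta\ge n^{-1/4}$, it follows that $k\le Cr\log n$.

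\smallskip
(ii) By Talagrand's theorem~\cite{Talagrand}, an $n$-dimensional subspace $X$ of $L_1$ is $2$-isomorphic to a subspace of $\ell_1^M$ with $M\le Cn\log n$. So we may assume $X\subset\ell_1^M$. Put $m:=\lfloor n/2\rfloor$ and $\tau:=n^{-1/4}$. Choose $x_1,x_2,\dots$ in the unit ball of $X$ for as long as possible, each at Euclidean distance at least $\tau$ from the span of its predecessors.

Suppose the process stops before $m$ vectors are chosen. Take an $m$-dimensional subspace of $X$ orthogonal to all the chosen vectors. The orthogonal projection onto it has norm at most $\tau\sqrt M$ on $X$, and it has the required properties.

Otherwise let $A$ be the $M\times m$ matrix with columns $x_1,\dots,x_m$. Then $\det(A^\top A)\ge\tau^{2m}$. By the Cauchy--Binet formula, there is a set $J$ of $m$ rows with
$$
|\det A_J|\ge\tau_1^m,\qquad \tau_1:=\tau\sqrt{m/(eM)} .
$$
The operator $Sx:=A(x|_J)$ on $X$ has rank $m$ and norm at most $1$. Its nonzero eigenvalues are those of $A_J$. If exactly $k$ of them have modulus at least $\tau_1/e$, then $\tau_1^m\le(\tau_1/e)^{m-k}$. So $k\ge m/\log(e/\tau_1)\ge cn/\log n$, and the operator $eS/\tau_1$ has the required properties.
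\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Standard auxiliary results}\label{app:standard}

\begin{lemma}[Matrix Bernstein inequality, {\cite[Theorem 1.6]{Tropp}}]\label{lem:bernstein}
Let $Z_k$ be independent centered $d_1\times d_2$ random matrices with $\|Z_k\|_\op\le L$. Suppose that $\sum\EE Z_kZ_k^\top$ and $\sum\EE Z_k^\top Z_k$ have norm at most $\nu$. Then for $t>0$,
$$
\PP\Bigl\{\Bigl\|\sum Z_k\Bigr\|_\op\ge t\Bigr\}\le(d_1+d_2)\exp\Bigl(-\frac{t^2}{2\nu+2Lt/3}\Bigr).
$$
\end{lemma}

\begin{lemma}[Sign matrices, {\cite[Theorems 5.39 and 5.65]{Vershynin}}]\label{lem:signs}
Let $G$ be a $d\times D$ matrix with independent entries uniform on $\{\pm d^{-1/2}\}$. Suppose that $d\le cD$ and $\sigma\log D\le cd$. Then, with probability at least $1-4e^{-cd}$, the eigenvalues of $GG^\top$ lie in $[D/(2d),2D/d]$, and $\frac12\|x\|_2^2\le\|Gx\|_2^2\le2\|x\|_2^2$ for all $x$ with at most $\sigma$ nonzero entries.
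\end{lemma}

\begin{lemma}[Krahmer--Mendelson--Rauhut, {\cite[Theorem 3.5(a)]{KMR}}]\label{lem:KMR}
Let $\mathcal A$ be a bounded set of matrices and $\xi$ a vector of independent random signs. For $q\ge1$,
$$
\Bigl\|\sup_{A\in\mathcal A}\|A\xi\|_2\Bigr\|_{L_q}\le C\Bigl(\gamma_2(\mathcal A,\|\cdot\|_\op)+\sup_{A\in\mathcal A}\|A\|_\HS+\sqrt q\sup_{A\in\mathcal A}\|A\|_\op\Bigr).
$$
\end{lemma}

The last lemma is a known inequality of Rosenthal type. We include its short proof.

\begin{lemma}[Coefficient splitting]\label{lem:split}
Let $1\le p\le2$ and $c_1,\dots,c_n\ge0$. Let $\chi_j$ be independent Bernoulli variables of mean $\theta\in[1/n,1)$, and put $\mu^p:=\EE(\sum_j\chi_jc_j^2)^{p/2}$. Then there is $J\subset[n]$ such that
$$
\theta\sum_{j\in J}c_j^p\le C\mu^p,\qquad \theta\sum_{j\notin J}c_j^2\le C\mu^2 .
$$
\end{lemma}

\begin{proof}
Let $J$ index the $\lfloor1/\theta\rfloor$ largest $c_j$, and put $c_*:=\min_{j\in J}c_j$. Consider the events on which exactly one $j\in J$ has $\chi_j=1$. They give
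$$
\mu^p\ge\theta(1-\theta)^{|J|-1}\sum_{j\in J}c_j^p\ge\frac\theta e\sum_{j\in J}c_j^p .
$$
This is the first bound. Since $\theta|J|\ge1/2$, it also shows that $c_*\le C\mu$.

Let $W:=\sum_{j\notin J}\chi_jc_j^2$, so that the second bound reads $\EE W\le C\mu^2$. If $\EE W\le c_*^2$, we are done. Otherwise $\EE W^2\le(\EE W)^2+c_*^2\,\EE W\le2(\EE W)^2$. The Paley--Zygmund inequality then gives $\PP\{W\ge\EE W/2\}\ge1/8$, and hence $\EE W\le C\mu^2$.
\end{proof}

\end{document}
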